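\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\Fb}{\overline{\mathbb{F}}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\sK}{\mathcal{K}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\jet}{\operatorname{jet}}

\title[Representations as a sum of three cubes]{{\bf Representations of a polynomial as a sum of three cubes}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove Hardy and Littlewood's Hypothesis K for cubes over $\bF_q[t]$, for every $q$ prime to $3$ and every polynomial which is not a constant multiple of a cube. For $k$-th powers, we prove it away from the closure of the rational curves of bounded degree which have a single contact with the Fermat hypersurface.
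\end{abstract}
\maketitle

\section{Introduction}

In their work on Waring's problem, Hardy and Littlewood proposed that an integer $n$ has $O(n^\epsilon)$ representations as a sum of $k$ positive $k$-th powers \cite{HL}. This is known as Hypothesis K. Mahler disproved it for $k=3$ by means of the identity
$$(9u^4)^3+(3uv^3-9u^4)^3+(v^4-9u^3v)^3=v^{12},$$
which parametrizes a rational plane quartic meeting the Fermat cubic in one point \cite{Ma}. His counterexamples are all cubes, and it is not known whether there are others. The same question can be asked for polynomials over a finite field, where the size of $n$ is $|n|=q^{\deg n}$.

\begin{quote}
Fix $q$, and let $n\in\bF_q[t]$ have degree at most $3d$. How many solutions of degree at most $d$ can the equation $x_1^3+x_2^3+x_3^3=n$ have? Are curves such as Mahler's the only obstruction to Hypothesis K?
\end{quote}

Fixing $x_3$ and factoring $x_1^3+x_2^3$ gives the bound $O(q^{d+\epsilon d})$, and we know of no smaller exponent in the literature which holds for every non-cube. Much more is known on average over $n$. Glas and Hochfilzer obtained the expected bound for the mean square \cite{GH}, and Browning, Glas and Wang removed the $\epsilon$ from it under the Ratios Conjecture \cite{BGW}. Sawin \cite{Sa} and Hase-Liu \cite{Ha} have used geometry to study Waring's problem with more variables. Glas bounded the number of points on del Pezzo surfaces by combining the dimension of a space of curves with B\'ezout's theorem \cite{Gl}. That method loses a factor $C^d$, so it approaches the expected exponent only as $q$ tends to infinity.

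We answer the question for every $q$ prime to $3$. If $n$ is not a constant multiple of a cube, then Theorem \ref{cubes} states that
$$\#\{x\in\bF_q[t]^3:\ \deg x_i\le d,\ x_1^3+x_2^3+x_3^3=n\}=O_{q,\epsilon}(q^{\epsilon d})$$
for every $\epsilon>0$, uniformly in $n$ and $d$. Taking $d=\lceil\frac13\deg n\rceil$ gives the bound $O(|n|^\epsilon)$ of Hypothesis K. The result holds for any nonsingular ternary cubic form. Cubes must be excluded, since $u^3+(-u)^3+m^3=m^3$, and the theorem also contains a bound for these.

The proof has a geometric part and a counting part. By a form of Mori's bend and break \cite{Mo}, a family of solutions of large dimension produces rational curves of bounded degree having a single contact with the cubic. There are finitely many such curves, because a limit of rational curves cannot contain the cubic. This argument is used over $\mathbb{C}$ by Cadman and Chen \cite[\S 3]{CC}, and it remains valid in positive characteristic, where tangent space computations are unreliable. It follows that the solutions form a variety of dimension $o(d)$.

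We have only an exponential bound for the degree of this variety, and most of the paper is spent counting its points without using the degree. We use interpolation determinants, following Bombieri and Pila \cite{BP}, but form them from a solution and its first $P-1$ derivatives. The derivatives are weighted as in the jet differentials of Green and Griffiths \cite{GG}. As in Demailly's work \cite{De}, the main terms then acquire a factor $1+\frac12+\cdots+\frac1P$ which the errors lack. Since the determinant may vanish on actual solutions, we evaluate it on deformations of them and record its order in the deformation parameter. If there are too many solutions, passing to a congruence class raises this order by a definite amount, and repeating the step gives a contradiction.

Finally, most of the argument applies to $k$-th powers. Theorem \ref{powers} proves Hypothesis K outside a closed subset of $\bP^{k-1}$ which does not depend on $n$. For $k\ge4$, we show that this subset is proper only when the characteristic is congruent to $1$ modulo $k$. The method uses differentiation in $t$ and gives no result over $\mathbb{Z}$.

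\subsection*{Notation}

We fix $k\ge3$, a finite field $\bF_q$ of characteristic $p\nmid k$, and a nonsingular form $F$ of degree $k$ in $k$ variables over $\bF_q$. Let $\Fb$ be an algebraic closure of $\bF_q$, and let $K=\Fb(t)$. Let $V$ be the affine space of $k$-tuples of polynomials in $t$ of degree at most $d$, and let $W$ be that of polynomials of degree at most $kd$. For a nonzero $n\in W(\bF_q)$ we put
$$N=\dim V=k(d+1),\qquad G(z)=F(z)-n,\qquad M=G^{-1}(0)\subseteq V.$$
The words ``for large $d$'' and the notation $o(1)$ are always uniform in $n$ and in any sets of solutions involved.

The Hasse derivatives $D^j$ are defined by $f(t+\zeta)=\sum D^jf(t)\zeta^j$. Valuations are real and written additively. The valuation of a vector or polynomial is the least valuation of its coefficients, unless we say otherwise.

\section{Rational curves with a single contact}

In this section we bound the dimension of $M$ away from a closed subset of $\bP^{k-1}$, and then study this subset.

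\begin{definition}
Let $S_e\subseteq\bP^{k-1}_{\Fb}$ be the Zariski closure of the union of the images of all nonconstant polynomial maps $f:\bA^1\to\bA^k$ of degree at most $e$ such that $F(f)$ is a nonzero constant.
\end{definition}

A point $x\in M(\Fb)$ determines a point of $\bP^{k-1}(K)$, and we say that $x$ \emph{lies on} $S_e$ if this point is in $S_e(K)$.

\begin{lemma}
\label{dimension}
If $x\in M(\Fb)$ does not lie on $S_e$, then $\dim_xM\le k(d/e+1)$.
\end{lemma}

\begin{proof}
Let $\ell=\lfloor d/e\rfloor+1$. Choose distinct $\theta_1,\ldots,\theta_\ell\in\Fb$ with $n(\theta_i)\ne0$ and $x(\theta_i)\notin S_e$. If $\dim_xM>k\ell$, then the conditions $z(\theta_i)=x(\theta_i)$ define an affine subvariety of $M$ of positive dimension. It therefore has a point $z$ of negative valuation over the algebraic closure of $\Fb((r))$. Write
$$z=x(\theta_i)+\sum_{j\ge1}a_{ij}(t-\theta_i)^j,$$
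and choose $\rho_i$ so that $\min_jv(a_{ij}\rho_i^j)=0$. Then $v(\rho_i)>0$. The reduction $f_i(u)$ of $z(\theta_i+\rho_iu)$ is nonconstant, with $f_i(0)=x(\theta_i)$ and $F(f_i)=n(\theta_i)$.

Let $\lambda$ be a linear form over $\Fb$ which is nonzero on the leading coefficient of each $f_i$. The polynomial $\lambda(z)$ has $\deg f_i$ roots in the disc $v(t-\theta_i)\ge v(\rho_i)$. These discs are disjoint, so $\sum\deg f_i\le d$. Hence some $f_i$ has degree at most $e$, contrary to the choice of $\theta_i$.
\end{proof}

\begin{prop}
\label{finite}
If $k=3$, then $S_e$ is a finite union of rational curves. Each has a birational parametrization by coprime binary forms $f(u,v)$ such that $F(f)$ is a constant multiple of $v^{3\deg f}$.
\end{prop}

\begin{proof}
Let $E$ be the cubic $F=0$. A map $f$ of degree $e'\le e$ as in the definition extends to a morphism $\bP^1\to\bP^2$ with $f^*E=3e'\cdot\infty$. So the cycle $f_*[\bP^1]$ cuts out on $E$ a divisor of the form $3e'\xi$. There are finitely many such divisors in $|\sO_E(e')|$, since multiplication by $3e'$ is a finite map on $E$.

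Let $Y\subseteq|\sO_{\bP^2}(e')|$ be the closure of the set of these cycles. Every component of a member of $Y$ is a rational curve \cite[II.2]{Ko}, so no member contains $E$. Restriction to $E$ is therefore a linear projection whose center misses $Y$, and it is a finite morphism on $Y$. Since its image is finite, so is $Y$. Finally, $f$ factors through the normalization of its image, so only one point of this normalization maps to $E$.
\end{proof}

For larger $k$ we use the relation between coniveau and congruences for point counts, in the manner of Esnault \cite{Es}. We need Deligne's theorem that, for a variety $Y$ over $\bF_{q'}$ and $i>\dim Y$, the Frobenius eigenvalues on $H^i_c(Y)$ are divisible by $q'$ as algebraic integers \cite[5.2.2]{Del}. Cohomology is geometric and $\ell$-adic.

\begin{prop}
\label{proper}
If $F=x_1^k+\cdots+x_k^k$ and $p\equiv1\pmod k$, then $S_e\ne\bP^{k-1}$.
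\end{prop}

\begin{proof}
Let $X\subseteq\bA^k$ be the smooth hypersurface $F=1$. If $S_e=\bP^{k-1}$, then a family of nonconstant maps $\bA^1\to X$ dominates $X$. Cutting its base by general hyperplanes, we obtain a dominant map $\varphi:\bA^1\times Y\to X$ with $Y$ smooth and affine of dimension $k-2$. It is finite and flat over a dense open $X^\circ\subseteq X$. Let $\bF_{q'}$ be a field of definition for all of this.

We have $H^{k-1}(\bA^1\times Y)=H^{k-1}(Y)=0$, while pullback by $\varphi$ is injective on the cohomology of $X^\circ$. Hence $H^{k-1}(X)\to H^{k-1}(X^\circ)$ is zero. By duality, $H^{k-1}_c(X)$ injects into $H^{k-1}_c(X\setminus X^\circ)$. Since $H^i_c(X)=0$ for $i<k-1$, Deligne's theorem and the trace formula show that $q'$ divides $\#X(\bF_{q'})$.

On the other hand, $\#X(\bF_{q'})\equiv\sum_x\bigl(1-(F(x)-1)^{q'-1}\bigr)\pmod p$, and only the monomial $(x_1\cdots x_k)^{q'-1}$ contributes to the sum. Up to sign, its coefficient is $(q'-1)!/(((q'-1)/k)!)^k$. This is prime to $p$, because each base $p$ digit of $(q'-1)/k$ equals $(p-1)/k$. We have a contradiction.
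\end{proof}

\section{Determinants of jets}

Fix positive integers $P$ and $w$. Take variables $X_{ij}$ for $1\le i\le k$ and $0\le j<P$, and give $X_{ij}$ the weight $j+1$. Let $R_w$ be the space of polynomials of weight at most $w$, over whichever field is being considered, and let $h=\dim R_w$.

For points $p_1,\ldots,p_h\in\bA^{kP}$, let $\Delta(p_1,\ldots,p_h)$ be the determinant of the values of the monomials in $R_w$. A $k$-tuple $z$ of polynomials in $t$ gives the point $\jet z=(D^jz_i)$, and we write $\Delta(z_1,\ldots,z_h)$ for the determinant at $h$ such points. It is a polynomial in $t$.

For a positive integer $u$, put
$$s(u)=\sum_{l\ge1}\dim R_{w-lu}.$$
The exponents of $X_{ij}$ in the monomials of $R_w$ add up to $s(j+1)$, so the degrees of these monomials add up to
$$\sigma=k\sum_{j<P}s(j+1).$$
More generally, a nonzero polynomial $\phi$ of weight at most $u$ defines a flag of subspaces $\phi^lR_{w-lu}$. A lattice in $R_w$ over a valuation ring has a basis adapted to this flag. Its members have the form $\phi^lf'$ with $f'\in R_{w-lu}$, and the exponents $l$ add up to $s(u)$. Both of the following lemmas rest on this observation.

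\begin{lemma}
\label{divisibility}
Let $\Omega$ be a field, let $\theta\in\Omega$, and let $\Phi$ be an irreducible polynomial over $\Omega$ in $k$ variables, of degree at most $k$. If $z_1,\ldots,z_h\in\Omega[t]^k$ satisfy $\Phi(z_a(\theta))=0$, then
$$\ord_\theta\Delta(z_1,\ldots,z_h)\ge\sum_{j<P}s(j+k).$$
\end{lemma}

\begin{proof}
Let $\tau=t-\theta$, and let $\Phi_j$ be the coefficient of $\zeta^j$ when $\Phi$ is evaluated at $(\sum_jX_{ij}\zeta^j)_i$. Define
$$Y_{-1}=0,\qquad\phi_j=\Phi_j-Y_{j-1},\qquad Y_j=\phi_j/\tau.$$
Then $\phi_j$ has weight at most $j+k$, and $Y_j(\jet z_a)=D^j(\Phi(z_a)/\tau)$ is a polynomial in $t$.

Let $A_0=\Omega[[\tau]][X]$ and $A_{j+1}=A_j[Y_j]$. We claim that $A_j/\tau$ is a domain in which $\phi_j\ne0$. This is clear for $j=0$. If it holds up to $j$, then $(\tau,\phi_j)$ is a regular sequence, so $A_{j+1}=A_j[Y]/(\tau Y-\phi_j)$. Eliminating $Y_0,\ldots,Y_{j-1}$ shows that $A_{j+1}/\tau$ is the polynomial ring in $Y_j$ over $\Omega[X]/(\Phi_0)$, and the claim follows for $j+1$.

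Thus the $\tau$-adic order on $A_j$ is a valuation, and $\Lambda_j=A_j\cap R_w$ is a lattice over $\Omega[[\tau]]$. If $\phi_j^lf'\in A_j$, then $f'\in A_j$, and so $\tau^{-l}\phi_j^lf'\in A_{j+1}$. Using an adapted basis, we see that $\Lambda_{j+1}/\Lambda_j$ has length at least $s(j+k)$. The lemma follows, since $\Lambda_0$ is spanned by the monomials and every element of $\Lambda_P$ is integral at each $\jet z_a$.
\end{proof}

The next lemma is a version of the Schwarz lemma. We use Robinson's theorem that nontrivially valued algebraically closed fields have quantifier elimination \cite{Ro}, \cite{vdD}. That is, a first order formula is equivalent, in all such fields at once, to a Boolean combination of conditions $v(f)\ge v(g)$, where $f$ and $g$ are polynomials over $\mathbb{Z}$ in its free variables. In particular, a first order statement keeps its truth value under an extension of such fields.

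\begin{lemma}
\label{schwarz}
There is a constant $C=C(k,P,w)$ with the following property. Let $(\sK,v)$ be an algebraically closed valued field with valuation ring $\sO$ and an element $r$ of valuation $1$. Let $S\subseteq\sO^{kP}$ be a finite set such that the minimum $\omega$ of $v(\Delta)$ on $S^h$ is finite. Let $J$ be a set of pairs $(i,j)$.

Then there is a nonzero polynomial $\Theta$ over the residue field, of degree at most $C$ in the variables indexed by $J$, such that
\begin{equation}
\label{gain}
v(\Delta(p_1,\ldots,p_h))\ge\omega+\sum_{(i,j)\in J}s(j+1)
\end{equation}
whenever $c\in\sO^J$ has $\Theta(\bar c)\ne0$ and $p_1,\ldots,p_h\in S$ have $v(X_J(p_a)-c)\ge1$.
\end{lemma}

\begin{proof}
Choose a tuple in $S^h$ attaining $\omega$, and let $\psi_1,\ldots,\psi_h\in R_w$ be the Lagrange basis dual to it. By Cramer's rule, $S$ is contained in
$$S_0=\{p\in\sO^{kP}:v(\psi_b(p))\ge0\text{ for all }b\}.$$
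The minimum of $v(\Delta)$ on $S_0^h$ is still $\omega$. We prove the lemma with $S_0$ in place of $S$.

First we treat a generic $c$. List the variables in $J$ as $u_1,u_2,\ldots$, with weights $w_1,w_2,\ldots$. Let $\sK_0=\sK$, and let $\sK_i$ be an algebraic closure of $\sK_{i-1}(c_i)$, where $c_i$ is an indeterminate with the Gauss valuation. Let $S_i\subseteq S_{i-1}$ be defined by $v(u_i-c_i)\ge1$, and let $\omega_i$ be the infimum of $v(\Delta)$ on $S_i(\sK_i)^h$. We claim that $\omega_i\ge\omega_{i-1}+s(w_i)$.

If $\omega_{i-1}=\infty$, then $\Delta$ also vanishes on $S_{i-1}(\sK_i)^h$ and the claim holds. Otherwise, fix $\gamma>0$ and choose $p'_1,\ldots,p'_h\in S_{i-1}(\sK_{i-1})$ with $v(\Delta(p'))\le\omega_{i-1}+\gamma$; we may take $\gamma$ rational. The Lagrange basis of this tuple has valuation at least $-\gamma$ on $S_{i-1}(\sK_{i-1})$, and hence on $S_{i-1}(\sK_i)$. The same is then true of the lattice
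$$\Lambda=\{f\in R_w:v(f(p'_a))\ge0\text{ for all }a\},$$
taken over $\sK_i$. Since $v(u_i(p'_a)-c_i)=0$, the relation $(u_i-c_i)^lf'\in\Lambda$ implies $f'\in\Lambda$. Such an element has valuation at least $l-\gamma$ on $S_i$. Computing the determinant in an adapted basis of $\Lambda$ gives $\omega_i\ge\omega_{i-1}+s(w_i)-h\gamma$. This proves the claim.

Now consider the statement that (\ref{gain}) holds for all $p_a\in S_0$ with $v(X_J(p_a)-c)\ge1$. It is a first order formula in $c$. Its shape depends only on $k,P,w,J$, and its parameters are $r$, the coefficients of the $\psi_b$, and an element of valuation $\omega$. So its truth is determined by the valuations of boundedly many polynomials in $\sK[c]$ of bounded degree. Scale the nonzero ones to have valuation $0$, and let $\Theta$ be the product of their reductions. If $\Theta(\bar c)\ne0$, then each has the same valuation at $c$ as at the generic point, where the statement was just proved.
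\end{proof}

\section{Dealing with multiple solutions}

We need points near a solution $x$ to which Lemma \ref{divisibility} applies at almost $N$ values of $\theta$, and whose determinant is not too small. The difficulty is that $M$ may be far from reduced at $x$. Fix $0<\delta<1/4$, and put
$$L=\lceil k^{2k/\delta}\rceil.$$
For $x\in M(\Fb)$, let $\sX\subseteq\bA^1\times V\times W$ be the closure of the set of triples $(r,y,g)$ with
$$r\ne0,\qquad g=r^{-L}G(x+ry).$$
This is an irreducible variety of dimension $N+1$, so each component of its fiber $r=0$ has dimension $N$. The proof of the first lemma uses polar curves, as in Teissier's theory of multiplicities \cite{Te}.

\begin{lemma}
\label{polar}
For large $d$, if $\dim_xM\le\delta d$, then the fiber $r=0$ has a component $E_x$ whose projection to $W$ has dimension at least $N-3\delta d$.
\end{lemma}

\begin{proof}
Take linear forms $\ell_1,\ldots,\ell_N$ in $z-x$ and linear forms $\lambda_1,\ldots,\lambda_N$ on $W$, with coefficients algebraically independent over $\Fb$. Let $j_0=\lceil\delta d\rceil$. For $j\ge j_0$, the point $x$ is an isolated solution of
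$$\ell_1=\cdots=\ell_j=0,\qquad\lambda_1G=\cdots=\lambda_{N-j}G=0.$$
Indeed, the first equations isolate $x$ in $M$, and the others come from a linear system without base points outside $M$. The multiplicity $e_j$ of this solution satisfies $1\le e_j\le k^N$ by B\'ezout's theorem. Hence there is a $j$ with $j_0\le j<2j_0$ and $e_j/e_{j+1}\le k^{N/j_0}\le L$.

The equations common to the systems for $j$ and $j+1$ define a complete intersection curve at $x$. Its intersection numbers with $\lambda_{N-j}G$ and $\ell_{j+1}$ are $e_j$ and $e_{j+1}$. These two linear forms are generic over a field of definition of the curve, so it has a branch on which
$$\ord G(z)\le L\ord(z-x).$$
Choose a Puiseux parameter $r$ on the branch so that $\ord G(z)=L$. Then $(z-x)/r$ has a limit $y_0$, and $r^{-L}G(z)$ has a nonzero limit $g_0$. The vector $g_0$ is annihilated by $N-j-1$ generic linear forms, so it has transcendence degree at least $N-j-1\ge N-3\delta d$ over $\Fb$. Take for $E_x$ a component containing $(0,y_0,g_0)$.
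\end{proof}

Next we choose coordinates on $E_x$ in the same way for many solutions at once. The determinant in the proof is an analogue of the folded Wronskian of \cite{GK}.

\begin{lemma}
\label{coordinates}
Let $d$ be large, and let $Z\subseteq M(\bF_q)$ consist of points with $\dim_xM\le\delta d$. There are disjoint finite sets $A,B_1,\ldots,B_k\subseteq\Fb$ and a subset $Z'\subseteq Z$ with $|Z'|\ge q^{-4k\delta d-o(d)}|Z|$ such that the following hold.
\begin{enumerate}
\item For $\theta\in B_i$, the value $x_i(\theta)$ is the same for all $x\in Z'$.
\item For each $x\in Z'$, the functions
$$c_\theta=g(\theta)\quad(\theta\in A),\qquad c_\theta=y_i(\theta)\quad(\theta\in B_i)$$
form a transcendence basis of $\Fb(E_x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $x$ and let $(y,g)$ be the generic point of $E_x$. Over the algebraic closure of $\Fb(g)$, the locus of $y$ is a variety of dimension $b\le3\delta d$. Let $\mathcal T\subseteq V$ be its tangent space at a smooth point. Let $\mathcal T_i$ be the space of $i$-th entries of those vectors in $\mathcal T$ whose first $i-1$ entries vanish, and let $b_i=\dim\mathcal T_i$. Then $\sum b_i=b$. Choose a basis $f_\alpha$ of $\mathcal T_i$ with distinct degrees, and form
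$$C_i(t)=\det\bigl(f_\alpha(t^{q^\beta})\bigr)_{0\le\alpha,\beta<b_i}.$$
By the rearrangement inequality, exactly one term has the largest degree. So $C_i\ne0$, and $\deg C_i\le dq^b$.

Let $m_0=\lceil4\delta d\rceil$, choose $\xi_1,\ldots,\xi_k$ at random in $\bF_{q^{m_0}}$, and put $B_i=\{\xi_i^{q^\beta}:0\le\beta<b_i\}$. With probability $1-o(1)$, these $b$ points are distinct and every $C_i(\xi_i)$ is nonzero. In that case the forms $y_i(\theta)$ for $\theta\in B_i$ are linearly independent on $\mathcal T$, and hence algebraically independent over $\Fb(g)$.

Fix $\xi_i$ which work for at least half of $Z$. By the pigeonhole principle, this half has a subset $Z'$ of the required size on which the numbers $b_i$ and the values $x_i(\xi_i)$ are constant. Statement (1) follows, because $x_i$ has coefficients in $\bF_q$.

We choose the $N-b$ points of $A$ one at a time. If $g$ is not algebraic over the values chosen so far, then by interpolation $g(\theta)$ is algebraic over them for only finitely many $\theta$. Since $Z'$ is finite, we can avoid these points for all $x\in Z'$, and also avoid the $B_i$.
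\end{proof}

Let $\bF'$ be an algebraically closed field of infinite transcendence degree over $\Fb$. Let $\Omega$ be an algebraic closure of $\bF'((r))$, with $v(r)=1$. Recall that $P$ and $w$ are fixed.

\begin{prop}
\label{deformation}
Let $d$ be large, and let $Z$ be as in Lemma \ref{coordinates}. There are a subset $Z_0\subseteq Z$ with $|Z_0|\ge q^{-5k\delta d}|Z|$, a set $T\subseteq\Fb$ with $N-h$ elements, and irreducible polynomials $\Phi_\theta$ over $\Omega$ of degree at most $k$ for $\theta\in T$, with the following property. For every $x\in Z_0$ there are $z_1,\ldots,z_h\in V(\Omega)$ such that
\begin{enumerate}
\item $v(z_a-x)\ge1$,
\item $\Phi_\theta(z_a(\theta))=0$ for all $\theta\in T$, and
\item $v(\Delta(z_1,\ldots,z_h))\le L\sigma$.
\end{enumerate}
\end{prop}

\begin{proof}
Apply Lemma \ref{coordinates} and fix $x\in Z'$. The function field of $\sX$ is $\Fb(r,z)$, where $z=x+ry$. Let $\nu$ be the valuation of a divisor lying over $E_x$ in the normalization of $\sX$, scaled so that $\nu(r)=1$.

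The substitutions $z\mapsto z+r^Lz'$ for $z'\in V$, and $r\mapsto\lambda r$ for $\lambda\in\Fb^*$, define actions of connected groups on $\sX$. They preserve the divisor $r=0$, and therefore preserve $\nu$. This has two consequences.

First, if $f\in\Fb[z]$ is nonzero, then
\begin{equation}
\label{cauchy}
\nu(f)\le L\deg f.
\end{equation}
Indeed, each coefficient of $f(z+r^Lz')$ as a polynomial in $z'$ is an $\Fb$-linear combination of its values, so it has valuation at least $\nu(f)$. One of these coefficients is a nonzero constant times $r^{L\deg f}$. The bound extends to polynomials with coefficients in $K$.

Second, the same reasoning gives $\nu(\sum r^if_i)=\min(i+\nu(f_i))$ for $f_i\in\Fb(z)$. If the value group is $\frac1e\mathbb{Z}$, we adjoin $\rho=r^{1/e}$ and extend $\nu$ by this formula. The residue field $\kappa$ of the extension is algebraic over $\Fb(E_x)$.

Since $P\le d+1$, the map $f\mapsto f(\jet z)$ embeds $R_w$ in $K[z]$. Choose a $K$-basis $f_1,\ldots,f_h$ of $R_w$, with coefficients in $\Fb[t]$, which is adapted both to the filtration by $\nu$ and to the filtration by degree. Write $\nu_b=\nu(f_b(\jet z))$. Then (\ref{cauchy}) gives $\sum\nu_b\le L\sigma$. By the second consequence above, the residues $\varphi_b\in\kappa[t]$ of the elements $r^{-\nu_b}f_b(\jet z)$ are linearly independent over $K$.

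The field $K(\varphi_1,\ldots,\varphi_h)$ has transcendence degree at most $h$ over $K$. So there is a set $T\subseteq A\cup\bigcup B_i$ of size $N-h$ such that the residues $\bar c_\theta$ for $\theta\in T$ are algebraically independent over this field. There are at most $N^h$ possibilities for $T$. Let $Z_0\subseteq Z'$ be a largest subset on which $T$ is constant.

Let $\kappa_0\subseteq\bar\kappa$ be the algebraic closure of $\Fb(\bar c_\theta:\theta\in T)$. The extension $\kappa_0(t)/K$ is regular and is free from $K(\varphi_1,\ldots,\varphi_h)$, so the two are linearly disjoint. Thus the $\varphi_b$ are linearly independent over $\kappa_0(t)$. Fix algebraically independent elements $\gamma_\theta\in\bF'$ for $\theta\in T$, the same for all $x$, and embed $\kappa_0$ in $\bF'$ by $\bar c_\theta\mapsto\gamma_\theta$. The $h$-fold tensor power of $\bar\kappa$ over $\kappa_0$ is a domain. Embedding it in $\bF'$ gives maps $\iota_1,\ldots,\iota_h:\kappa\to\bF'$ with $\det(\iota_a\varphi_b)\ne0$.

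Each $\iota_a$ lifts to an embedding of the valued field $\Fb(\rho,z)$ in $\Omega$. To see this, send $\rho$ to a fixed $e$-th root of $r$, and send each of the $N$ functions $c_\theta$ to $\iota_a(\bar c_\theta)$. This respects valuations, since the residues are algebraically independent. The remaining extension is algebraic. The lift exists because all extensions of a valuation to an algebraic closure are conjugate, and the decomposition group surjects onto the automorphism group of the residue extension.

Let $z_a$ be the image of $z$. Then (1) holds because $\nu(y)\ge0$. Statement (2) holds with
$$\Phi_\theta=F-n(\theta)-r^L\gamma_\theta\quad(\theta\in A),\qquad\Phi_\theta=X_i-x_i(\theta)-r\gamma_\theta\quad(\theta\in B_i).$$
These polynomials do not depend on $x$, and the first is irreducible since $F$ is. Finally, $\det(f_b(\jet z_a))$ has valuation $\sum\nu_b$, and it differs from $\Delta$ by an element of $K^*$. This proves (3).
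\end{proof}

\section{Passing to congruence classes}

We can now count the solutions at which $M$ has small dimension.

\begin{prop}
\label{counting}
Let $0<\epsilon<1$ and $\delta=\epsilon/(20k)$. For large $d$, fewer than $q^{\epsilon d}$ points $x\in M(\bF_q)$ satisfy $\dim_xM\le\delta d$.
\end{prop}

\begin{proof}
We first fix the parameters. With $L$ as in section 4, let
$$I=\lceil33kL/\epsilon\rceil,\qquad\eta=\epsilon/(12kI).$$
Choose $P$ so large that $H=\sum_{j<P}1/(j+1)$ satisfies
\begin{equation}
\label{harmonic}
\epsilon H/16\ge k+4k^2/\eta.
\end{equation}
As $w\to\infty$, the dimension $h$ is asymptotic to a constant times $w^{kP}$. So if $U=hw/(kP+1)$, then $s(u)/U\to1/u$. Choose $w$ so that $|s(u)/U-1/u|\le1/P$ for all $u\le P+k$. Then
\begin{equation}
\label{sums}
\sigma\le kU(H+1),\qquad\mu:=\sum_{j<P}s(j+k)\ge U(H-k).
\end{equation}
None of these choices depends on $d$ or $n$.

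Suppose that there are at least $q^{\epsilon d}$ solutions as in the statement. Proposition \ref{deformation} gives a set $Z_0$ of at least $q^{3\epsilon d/4}$ of them, together with $h$ points of $V(\Omega)$ for each. For a nonempty $Z\subseteq Z_0$, let $\Sigma_Z$ be the finite set of all points attached to members of $Z$. Let $\omega(Z)$ be the minimum of $v(\Delta)$ on $\Sigma_Z^h$. Then
\begin{equation}
\label{range}
0\le\omega(Z)\le L\sigma\le2kLUH.
\end{equation}

We claim that every $Z\subseteq Z_0$ with $|Z|\ge q^{\epsilon d/2}$ has a subset $Z'$ such that
\begin{equation}
\label{increment}
|Z'|\ge q^{-3k\eta d}|Z|,\qquad\omega(Z')\ge\omega(Z)+\epsilon UH/16.
\end{equation}
By the choice of $\eta$, this can be applied $I$ times starting from $Z_0$, and the result contradicts (\ref{range}). It remains to prove the claim. The set $Z'$ will be a congruence class modulo a power of a prime.
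\medskip

\noindent STEP 1: We choose the prime. Let $m=\lfloor\eta d/P\rfloor$ and $Q=q^m$. For large $d$, more than $d$ monic primes $\pi\in\bF_q[t]$ of degree $m$ have no root in $T$. Let $x$ be uniformly distributed on $Z$, and measure entropy with logarithms to the base $Q$.

For $1\le j\le P$, the residues of $x$ modulo $\pi^j$ for any $\lceil(d+1)/(jm)\rceil$ of these primes determine $x$. This number of primes is at most $2d/(jm)$, and $x$ has entropy at least $\epsilon d/(2m)$. By subadditivity, the entropy of $x$ modulo $\pi^j$ is at least $\epsilon j/4$ on average over $\pi$.

Let $\theta$ be a root of $\pi$. Order the values $D^jx_i(\theta)\in\bF_Q$ first by $j$ and then by $i$, and let $a_{ij}$ be the entropy of $D^jx_i(\theta)$ conditional on its predecessors. The entropy of $x$ modulo $\pi^j$ is $\sum_{j'<j}\sum_ia_{ij'}$. By partial summation and averaging, we can fix a prime $\pi$ for which
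$$\sum_{i,j}\frac{a_{ij}}{j+1}\ge\frac{\epsilon H}4.$$

\noindent STEP 2: We choose the class. Let $J(x)$ be the set of $(i,j)$ such that the value $D^jx_i(\theta)$ has conditional probability at most $d^{-2}$, given its predecessors. This set is the same for all roots $\theta$ of $\pi$. The values of probability greater than $d^{-2}$ contribute at most $2\log_Qd=o(1)$ to $a_{ij}$, and there are at most $Q$ others. Hence
$$a_{ij}\le\Pr[(i,j)\in J(x)]+o(1).$$
Since the sum below never exceeds $kH$, it follows that
\begin{equation}
\label{weight}
\sum_{(i,j)\in J(x)}\frac1{j+1}\ge\frac{\epsilon H}8
\end{equation}
with probability at least $\epsilon/(8k)-o(1)$.

For each root $\theta$ of $\pi$, define a valuation on $\Omega(t)$ by
$$v_\theta\Bigl(\sum b_l(t-\theta)^l\Bigr)=\min_l\bigl(v(b_l)+l/P\bigr),$$
and extend it to an algebraic closure. On polynomials we have $v_\theta\ge v$. Apply Lemma \ref{schwarz} to this valued field, the set $S=\jet\Sigma_Z$, and each $J$. We obtain at most $2^{kP}m$ polynomials $\Theta_{\theta,J}$ of degree at most $C$.

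The probability that $J(x)=J$ and $\Theta_{\theta,J}$ vanishes at $(D^jx_i(\theta))_{(i,j)\in J}$ is at most $kPCd^{-2}$. Indeed, if we substitute the values in order, then there is a first one which makes the polynomial identically zero. Given its predecessors, there are at most $C$ such values, and only those of probability at most $d^{-2}$ are relevant. Also, the probability that the class of $x$ modulo $\pi^{2P}$ contains fewer than $Q^{-2kP}|Z|/d$ elements of $Z$ is at most $1/d$.

These bad events have total probability $o(1)$. So there is an $x^0\in Z$ which avoids all of them and satisfies (\ref{weight}). Let $J=J(x^0)$, and let $Z'$ be the class of $x^0$ modulo $\pi^{2P}$. The first inequality in (\ref{increment}) holds.
\medskip

\noindent STEP 3: We estimate $\omega(Z')$. Let $\Delta\in\Omega[t]$ be a determinant attaining it. Every $z\in\Sigma_{Z'}$ satisfies $v_\theta(\jet z-\jet x^0)\ge1$ at each root of $\pi$. This follows from part (1) of Proposition \ref{deformation}, because $D^j(x-x^0)$ is divisible by $(t-\theta)^P$ for $x\in Z'$ and $j<P$. We apply Lemma \ref{schwarz} with $c=X_J(\jet x^0)$ and use (\ref{weight}) to obtain
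\begin{equation}
\label{lower}
v_\theta(\Delta)\ge\omega(Z)+U(\epsilon H/8-k)
\end{equation}
at every root $\theta$ of $\pi$.

On the other hand, $\deg\Delta\le d\sigma$, and Lemma \ref{divisibility} gives a factorization $\Delta=\Delta'\prod_{\alpha\in T}(t-\alpha)^\mu$. By (\ref{sums}), for large $d$,
$$\deg\Delta'\le dkU(H+1)-(kd-h)U(H-k)\le2k^2dU.$$
The point is that the two terms $dkUH$ cancel. Scale $\Delta'$ to have valuation $0$ and reduce it to $\bF'[t]$. At one of the $m$ roots $\theta$ of $\pi$, the reduction vanishes to order at most $2k^2dU/m$. Since $\theta\notin T$ and $Pm\ge\eta d/2$, this root satisfies
$$v_\theta(\Delta)=v_\theta(\Delta')\le v(\Delta')+\frac{2k^2dU}{Pm}\le\omega(Z')+\frac{4k^2U}{\eta}.$$
Comparing with (\ref{lower}) and using (\ref{harmonic}) gives the second inequality in (\ref{increment}).
\end{proof}

\section{Hypothesis K}

We conclude by combining the count with the geometry of section 2.

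\begin{thm}
\label{powers}
Let $0<\epsilon<1$ and $e=\lceil40k^2/\epsilon\rceil$. For every nonzero $n\in\bF_q[t]$ and every $d\ge0$, the equation $F(x)=n$ has $O(q^{\epsilon d})$ solutions in $\bF_q[t]^k$ which have degree at most $d$ and do not lie on $S_e$. The implied constant depends only on $q$, $k$ and $\epsilon$.

The set $S_e$ is a proper closed subset of $\bP^{k-1}$ if $k=3$, or if $F=x_1^k+\cdots+x_k^k$ and $p\equiv1\pmod k$.
\end{thm}

\begin{proof}
We may assume that $\deg n\le kd$ and that $d$ is large. By Lemma \ref{dimension}, these solutions have $\dim_xM\le k(d/e+1)\le\epsilon d/(20k)$, so Proposition \ref{counting} applies. The last statement follows from Propositions \ref{finite} and \ref{proper}.
\end{proof}

{\it Remark.} For $k\ge4$, an exceptional set is needed even when $n$ is not a power. If $\zeta^k=-1$, then $a^k+b^k$ has the representation $(u,\zeta u,a,b,0,\ldots,0)$ for every $u$. For $k=3$ the exceptional set affects only cubes.

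\begin{thm}
\label{cubes}
Let $q$ be prime to $3$, let $F$ be a nonsingular ternary cubic form over $\bF_q$, and let $\epsilon>0$. The following hold uniformly for $n\in\bF_q[t]$ and $d\ge0$.
\begin{enumerate}
\item If $n$ is not a constant multiple of a cube, then $F(x)=n$ has $O_{q,\epsilon}(q^{\epsilon d})$ solutions of degree at most $d$.
\item Let $n$ be any nonzero polynomial of degree at most $3d$, regarded as a binary form of degree $3d$. Let $a$ be the largest degree of a binary form whose sixth power divides $n$. Then $F(x)=n$ has $O_{q,\epsilon}(q^{a+\epsilon d})$ solutions of degree at most $d$ which do not lie on an inflectional tangent of the cubic $F=0$.
\end{enumerate}
\end{thm}

\begin{proof}
By Theorem \ref{powers}, it suffices to consider solutions lying on one of the finitely many curves of Proposition \ref{finite}. Let $f$ be the parametrization of such a curve. A solution on it, regarded as a triple of binary forms of degree $d$, can be written as $x=m\,f(u,v)$. Here $m,u,v$ are binary forms over $\Fb$, and $u,v$ are coprime and of the same degree. Then
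$$n=c\,(mv^{\deg f})^3$$
for a constant $c$. So $n$ is a constant multiple of a cube, which proves (1).

For (2), the curves with $\deg f=1$ are the inflectional tangents, so we assume $\deg f\ge2$. There are $O_q(1)$ solutions whose image in $\bP^2$ is a point. For any other solution, the curve is defined over $\bF_q$, and we can take $f,m,u,v$ over $\bF_q$. Since $v^6$ divides $n$, the divisor bound leaves $O(q^{\epsilon d})$ choices for $v$. There are then at most $q^{a+1}$ choices for $u$ and three for $m$.
\end{proof}

\end{document}
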